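\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\M{\mathbb{M}}
\def\e{\varepsilon}
\def\dv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\codim{\operatorname{codim}}
\numberwithin{equation}{section}

\begin{document}

\title{Critical Points of Elliptic Equations with Generic Coefficients Are Isolated in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for a generic smooth coefficient matrix $A$ in dimension $d\ge 3$, \emph{every} non-constant local solution of $\dv(A\nabla u)=0$ has only isolated critical points, all of finite multiplicity. The number of these points and the Betti numbers of the level sets are bounded in terms of the doubling index. These statements fail for the Laplacian, and the first one fails for every analytic operator. They follow from a transversality theorem that holds for all solutions at once. As an application we determine the role of the nondegeneracy condition on correctors in the estimates of Lin and Shen for critical sets in periodic homogenization. Without that condition their uniform Hausdorff measure estimate holds for generic smooth coefficients, but it is false in general, and the sharp bound is of order $\e^{-2}$.

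\medskip
\noindent{\it MR (2010) Subject Classification}: 35J15, 35B27, 35B38.
\end{abstract}

\section{Introduction}

This paper concerns the critical set $\mathcal{C}(u)=\{x:\nabla u(x)=0\}$ of a solution of a second-order elliptic equation in divergence form. We consider both a single operator and the family
\begin{equation}\label{op}
\mathcal{L}_\e=-\dv(A(x/\e)\nabla),\qquad 0<\e\le 1 .
\end{equation}
The usual hypotheses on the real $d\times d$ matrix $A$ in \eqref{op} are:
\begin{itemize}
\item (ellipticity) for some $\nu>0$ and all $y,\xi\in\R^d$,
\begin{equation}\label{ell}
A(y)\xi\cdot\xi\ge\nu|\xi|^2,\qquad |A(y)\xi|\le\nu^{-1}|\xi|;
\end{equation}
\item (periodicity) $A$ is invariant under translations by a lattice $\Gamma$;
\item (smoothness) $A$ is Lipschitz continuous.
\end{itemize}
Write $\widehat A$ for the homogenized matrix, $\chi$ for the first-order corrector, and $E_r=\{x: 2(\widehat A+\widehat A^T)^{-1}x\cdot x<r^2\}$. Let $u_\e$ be a non-constant solution of
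\begin{equation}\label{dbl}
\mathcal{L}_\e u_\e=0\ \text{ in }E_2,\qquad u_\e(0)=0,\qquad \fint_{E_2}u_\e^2\le 4^N\fint_{E_1}u_\e^2 .
\end{equation}
For $d=2$, Lin and Shen \cite{LS2} showed that $u_\e$ has at most $C(N)$ critical points in $E_{1/2}$. For $d\ge3$ they proved in \cite{LS3} that
\begin{align}
\big|\{x:\dist(x,\mathcal{C}(u_\e)\cap E_{1/2})<r\}\big|&\le C(N)r^2\quad (0<r<1),\label{mink}\\
\mathcal{H}^{d-2}(\mathcal{C}(u_\e)\cap E_{1/2})&\le C(N),\label{haus}
\end{align}
under the extra assumption
\begin{equation}\label{inv}
\inf\det(I+\nabla\chi)>0 .
\end{equation}
This assumption holds automatically in the plane, but not in higher dimensions \cite{BMN}. It is shown in \cite{LS3} to be necessary for \eqref{mink} in the range $r>\e^{d/(d-2)}$. That leaves open whether it is needed for smaller $r$, or for \eqref{haus}.

For a single operator, the study of critical and singular sets goes back to \cite{HS,Lin,HHL,HHHN}. Naber and Valtorta \cite{NV} bounded $\mathcal{H}^{d-2}(\mathcal{C}(u))$ in terms of the doubling index for Lipschitz coefficients; see \cite{HJ} for H\"older coefficients and \cite{Zhu} for the plane. For harmonic functions, the quadratic bound conjectured in \cite{Lin} is treated in the recent papers \cite{SZ,Sharp}.

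All of these estimates are $(d-2)$-dimensional, and no more can be said for any analytic $A$. Indeed, the Cauchy--Kovalevskaya solution with data $u=0$, $\partial_du=x_1$ on $\{x_d=0\}$ is critical along $\{x_1=x_d=0\}$. Even isolated critical points cannot be counted. The harmonic functions
\[
x_1^2-x_2^2+e^{-3k}\big(\cosh kx_1\cos kx_3-1\big)
\]
have bounded doubling index in $B(0,2)\subset\R^3$ and at least $ck$ nondegenerate critical points in $B(0,1)$. Likewise, Koirala \cite{K} has shown that the doubling index of a harmonic function does not control the Betti numbers of its nodal set, contrary to a bound claimed in \cite{LL}.

We show that none of this happens for a generic smooth operator. Let $X$ be an open subset of $\R^d$ or a torus $\R^d/\Gamma$. In the second case coefficients are regarded as periodic functions, and solutions live on open subsets of $\R^d$. Fix a linear space $\M$ of real $d\times d$ matrices with $I\in\M$, for instance all matrices, the symmetric ones, or the scalar ones. Let $\M_+$ consist of the elements of $\M$ with positive definite symmetric part, and put
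\[
\mathcal{A}=C^\infty(X;\M_+).
\]
With the topology of locally uniform convergence of all derivatives, $\mathcal{A}$ is a Baire space. A subset is \emph{residual} if it contains a countable intersection of dense open sets.

The \emph{multiplicity}, or Milnor number, of a smooth function $u$ at $x$ is
\[
\mu(u,x)=\dim \R[[y]]/(\partial_1\hat u,\dots,\partial_d\hat u),
\]
where $\hat u$ is the Taylor series of $u(x+y)$ at $y=0$. A critical point of finite multiplicity is isolated, and near it $u$ is a polynomial in suitable smooth coordinates \cite{AGV,T}.

Our main result is as follows.

\begin{thm}\label{main}
Let $d\ge3$. There is a residual set $\mathcal{G}\subset\mathcal{A}$ with the following property. If $A\in\mathcal{G}$, $\lambda\in\R$, and $u$ is any non-constant solution of
\begin{equation}\label{eq}
-\dv(A\nabla u)=\lambda u
\end{equation}
in any connected open set, then $\mu(u,x)<\infty$ at every point $x$. In particular, the critical points of $u$ are isolated.
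\end{thm}

The set $\mathcal{G}$ does not depend on the solution, the domain, the boundary data or $\lambda$. Thus for $A\in\mathcal{G}$ gradients of solutions obey the identity theorem of one complex variable: if $\nabla u$ vanishes on a set with an interior accumulation point, then $u$ is constant. The same set $\mathcal{G}$ is used in the next two theorems.

\begin{thm}\label{count}
Let $d\ge3$, $A\in\mathcal{G}$, $N\ge1$, and let $B(x_0,2r)$ be a ball whose closure lies in the domain of $A$. There is a constant $C$ such that every non-constant solution of
\[
\dv(A\nabla u)=0\ \text{ in }B(x_0,2r),\qquad u(x_0)=0,\qquad \fint_{B(x_0,2r)}u^2\le4^N\fint_{B(x_0,r)}u^2
\]
satisfies
\begin{equation}\label{count1}
\#\big(\mathcal{C}(u)\cap\overline{B}(x_0,r)\big)\le C
\quad\text{and}\quad
\sup_{c\in\R}\ \sum_j b_j\big(\{u=c\}\cap\overline{B}(x_0,r)\big)\le C .
\end{equation}
Here $b_j$ are the Betti numbers in \v{C}ech cohomology. If $A$ is periodic, $C$ depends only on $A$, $r$ and $N$.
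\end{thm}

\begin{thm}\label{hom}
Let $d\ge3$, let $A$ be elliptic, periodic and Lipschitz, and let $u_\e$ be a non-constant solution of \eqref{dbl}. The constants $C(N)$ below depend on $A$ and $N$, but not on $\e$.
\begin{enumerate}
\item[(i)] If $A\in\mathcal{G}$, then
\begin{equation}\label{hom1}
\#(\mathcal{C}(u_\e)\cap E_{1/2})\le C(N)\e^{-d}.
\end{equation}
Hence \eqref{haus} holds, and \eqref{mink} holds for $r\le\e^{d/(d-2)}$, without the assumption \eqref{inv}. If \eqref{inv} also holds, then $\e^{-d}$ may be replaced by $\e^{2-d}$.
\item[(ii)] For every $A$ we have $\mathcal{H}^{d-2}(\mathcal{C}(u_\e)\cap E_{1/2})\le C(N)\e^{-2}$.
\item[(iii)] Both rates are sharp. There are a smooth symmetric $A$ and solutions of \eqref{dbl}, with $N$ fixed and $\e\to0$, such that
\[
\mathcal{H}^{d-2}(\mathcal{C}(u_\e)\cap E_{1/2})\ge c\e^{-2}.
\]
There is also a nonempty open set of smooth symmetric matrices $A$ for which the order $\e^{-d}$ in \eqref{hom1} is attained.
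\end{enumerate}
\end{thm}

The count in (i) under \eqref{inv} is the $d$-dimensional analogue of the theorem in \cite{LS2}. The range of $r$ in (i) is exactly the one not excluded in \cite{LS3}. Coefficients of finite smoothness are treated in Corollary \ref{finite}. Our constants come from compactness and are not explicit. Some restriction on $A$ is unavoidable, since the analytic matrices are dense and none of them lies in $\mathcal{G}$.

Theorem \ref{main} differs from the classical genericity results, such as Uhlenbeck's theorem on Morse eigenfunctions \cite{U}, which concern countably many solutions. The solutions of \eqref{eq} form an infinite-dimensional space and may vanish to arbitrarily high order, so Thom's transversality theorem cannot be applied by counting parameters. The closest precedents known to us are Tougeron's theorem that infinite multiplicity has infinite codimension among all germs \cite{T}, and the examples of Nirenberg \cite{Ni} and Jacobowitz--Treves \cite{JT}, in which a smooth perturbation destroys all non-constant local solutions of a first-order system.

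The proof compares two exponents. We perturb $A$ by independent random bumps of width $r$ and height $r^K$. On a ball of radius $r$, and to the accuracy needed, there are only $r^{-D}$ distinguishable bounded solutions. This is a form of the dimension estimate of Colding and Minicozzi \cite{CM}, and $D$ does not depend on how many derivatives we examine. For each of these solutions, the bumps nearby move the $\ell$-jet of the pair $(A,u)$ in every direction allowed by the equation. As in the quantitative transversality theory of Yomdin \cite{YC}, the probability of meeting a given set of codimension $k$ is then $O(r^{k/2})$. For large $\ell$ the degenerate jets have codimension much larger than $D$, and a union bound completes the argument.

The letters $C$ and $c$ denote positive constants that may change from line to line.

\section{Jets and multiplicities}

Let $\mathcal{P}_\ell$ be the space of real polynomials on $\R^d$ of degree at most $\ell$. We write $j^\ell_xf$ for the Taylor polynomial of degree $\ell$ of $f(x+\cdot)$ at the origin. For $p\in\mathcal{P}_\ell$, let $\pi p$ be the sum of the monomials of $p$ that have degree at most one in $y_d$; these are the Cauchy data of $p$ on $\{y_d=0\}$. For $\ell\ge2$ define
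\begin{gather*}
\mathcal{J}_\ell=\big\{(\lambda,a,p)\in\R\times(\mathcal{P}_\ell\otimes\M)\times\mathcal{P}_\ell:\ a(0)\in\M_+,\ \dv(a\nabla p)+\lambda p=O(|y|^{\ell-1})\big\},\\
V_\ell=(\mathcal{P}_\ell\otimes\M)\times\pi\mathcal{P}_\ell .
\end{gather*}
Since $a_{dd}(0)\neq0$, the equation determines the other coefficients of $p$ from $(\lambda,a,\pi p)$, by induction on the total degree and then on the degree in $y_d$. Thus $(\lambda,a,p)\mapsto(\lambda,a,\pi p)$ is a semialgebraic homeomorphism from $\mathcal{J}_\ell$ onto an open subset of $\R\times V_\ell$. If $u$ solves \eqref{eq} near $x$, then $(\lambda,j^\ell_xA,j^\ell_xu)\in\mathcal{J}_\ell$. We use the basic facts on semialgebraic sets and their dimension in \cite{BCR}.

The following transversality theorem is proved in Section \ref{s4}.

\begin{thm}\label{trans}
Let $d\ge3$, and let $Z_\ell\subset\mathcal{J}_\ell$ be semialgebraic sets with $\codim Z_\ell\to\infty$ as $\ell\to\infty$. Then for $A$ in a residual subset of $\mathcal{A}$ the following holds. For every $\lambda$, every non-constant solution $u$ of \eqref{eq} in a connected open set, and every point $x$ of that set,
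\[
(\lambda,j^\ell_xA,j^\ell_xu)\notin Z_\ell\quad\text{for infinitely many }\ell .
\]
\end{thm}

We now describe the sets to which it will be applied. Let $\mathfrak m$ be the maximal ideal of $\R[[y]]$. For an ideal $\mathcal{I}$, the numbers $\dim\R[[y]]/(\mathcal{I}+\mathfrak m^j)$ increase strictly until they stabilize, by Nakayama's lemma. Hence
\begin{equation}\label{nak}
\dim\R[[y]]/\mathcal{I}\ge\ell\quad\Longleftrightarrow\quad\dim\R[[y]]/(\mathcal{I}+\mathfrak m^\ell)\ge\ell .
\end{equation}
The right side says that certain minors vanish. So the condition $\mu(p,0)\ge\ell$ depends only on the $\ell$-jet of $p$, and it defines an algebraic cone in $\mathcal{P}_\ell$. The same equations describe this condition for complex polynomials.

For $c\in\R^d\setminus\{0\}$ let $q_c=|y|^2-2c\cdot y$, and let $S_c$ be the sphere $\{q_c=0\}$. The multiplicity of $p|_{S_c}$ at $0$ is the codimension of the ideal generated by $q_c$ and the minors $\partial_ip\,\partial_jq_c-\partial_jp\,\partial_iq_c$. By \eqref{nak}, the set
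\begin{equation}\label{Z}
Z_\ell=\big\{(\lambda,a,p)\in\mathcal{J}_\ell:\ \mu(p,0)\ge\ell,\ \text{ or }\ \mu(p|_{S_c},0)\ge\ell\text{ for some }c\ne0\big\}
\end{equation}
is semialgebraic.

\begin{lemma}\label{codim}
If $k\ge2$ and $\ell>k^d$, the set \eqref{Z} has codimension at least $k-d$ in $\mathcal{J}_\ell$.
\end{lemma}

\begin{proof}
Fix $(\lambda,a)$, and let $\mathcal{S}$ be the linear space of all $p$ with $(\lambda,a,p)\in\mathcal{J}_\ell$.

For $j\ge2$ consider the complex homogeneous polynomials $P$ of degree $j$ with $\dv(a(0)\nabla P)=0$. They include $(\zeta\cdot y)^j$ whenever $a(0)\zeta\cdot\zeta=0$, and these $\zeta$ span $\C^d$. So they form a linear system without base points. By Bertini's theorem one of them, say $P_j$, has no critical point in $\C^d\setminus\{0\}$. Then $P_j$ has multiplicity $(j-1)^d$ at the origin, and so does its sum with any terms of higher order \cite[\S12]{AGV}.

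For $2\le j\le k+1$ let $p_j\in\mathcal{S}\otimes\C$ have Cauchy data $\pi P_j$. Then $p_j=P_j+O(|y|^{j+1})$. Every nontrivial complex combination of $p_2,\dots,p_{k+1}$ therefore has multiplicity at most $k^d<\ell$. Thus the algebraic cone $\{\mu\ge\ell\}\subset\mathcal{S}\otimes\C$ meets a $k$-dimensional subspace only at the origin. It follows that its codimension is at least $k$, and so is the codimension of its real points in $\mathcal{S}$.

Next fix $c$, and let $\eta_1,\dots,\eta_{d-1}$ be coordinates on $S_c$ near $0$. The sphere is noncharacteristic, so the formal Cauchy problem on it is solvable. Hence restriction maps $\mathcal{S}$ linearly onto the space of all $\ell$-jets on $S_c$. In that space we repeat the argument with $\eta_1^j+\dots+\eta_{d-1}^j$ in place of $p_j$. We find that $\{p:\mu(p|_{S_c},0)\ge\ell\}$ has codimension at least $k$ in $\mathcal{S}$. Letting $c$ vary lowers the codimension by at most $d$.
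\end{proof}

The next lemma is a standard stability property. We include a proof because the perturbations are only smooth.

\begin{lemma}\label{stable}
Let $f$ be smooth near $0\in\R^d$, with $1\le\mu(f,0)=n<\infty$. There are a closed ball $\overline B$ centered at $0$ and a neighborhood of $f$ in $C^\infty(\overline B)$ in which every function has at most $n^d$ critical points in $\overline B$.
\end{lemma}

\begin{proof}
By Nakayama's lemma in the ring of smooth germs, we may write $y_i^n=\sum_jh_{ij}\partial_jf$ on a ball $\overline B\subset B(0,1)$, with $h_{ij}$ smooth. If $g$ is close to $f$, then $G_i=\sum_jh_{ij}\partial_jg$ is close to $y_i^n$, and $G_i$ vanishes at the critical points of $g$.

Suppose that $g$ has $m=n^d+1$ distinct critical points in $\overline B$. Kergin interpolation at these points \cite{Ke,Mi} is a linear projection from $C^{m-1}(\overline B)$ onto $\mathcal{P}_{m-1}$. It preserves the values at the points, and its norm is bounded independently of the points. Applying it to $G_i$ gives polynomials $Q_i$ that vanish at all $m$ points and whose coefficients are close to those of $y_i^n$. By Rouch\'e's theorem in $\C^d$, the map $(Q_1,\dots,Q_d)$ has exactly $n^d$ zeros in the complex unit ball, counted with multiplicity. This is a contradiction.
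\end{proof}

\section{Solutions and perturbations at a small scale}

We first count the solutions that can be told apart on a small ball. No regularity of the coefficients is needed here.

\begin{lemma}\label{entropy}
Let $A$ be measurable and satisfy \eqref{ell} in $B(z,s)$. Let $n\ge1$, and suppose that $ns^2\le c_0(d,\nu)$, where $c_0$ is small. For each $M\ge1$ there is $D=D(d,\nu,M)$ with the following property. For $0<\rho<s$, the set of all solutions of \eqref{eq} in $B(z,s)$ with $|\lambda|\le n$ and $\|u\|_{L^2(B(z,s))}\le1$ can be divided into at most $C\rho^{-D}$ classes, so that
\[
\Big(\fint_{B(z,\rho)}|u_1-u_2|^2\Big)^{1/2}\le C\rho^M
\]
whenever $u_1$ and $u_2$ are in the same class. The constant $C$ depends only on $d,\nu,M,n,s$.
\end{lemma}

\begin{proof}
We choose $c_0$ so that
\begin{equation}\label{coer}
\int\big(A\nabla w\cdot\nabla w-\lambda w^2\big)\ge\frac\nu2\int|\nabla w|^2
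\qquad\text{for } w\in H^1_0(B(z,s)),\ |\lambda|\le n .
\end{equation}

First fix $\lambda$. Let $\mathcal{S}_j$ be the Hilbert space of square integrable solutions in $B(z,2^{-j}s)$, with norm $(\fint u^2)^{1/2}$, and let $R_j:\mathcal{S}_j\to\mathcal{S}_{j+1}$ be restriction. By Caccioppoli's inequality, $R_j$ factors through the embedding of $H^1$ in $L^2$ on a ball. So its singular values satisfy $\sigma_i(R_j)\le Ci^{-1/d}$ with $C=C(d,\nu)$. Horn's inequality for products of singular values \cite{GK} gives
\[
\sigma_q(R_{m-1}\cdots R_0)^q\le\prod_{j=0}^{m-1}\prod_{i=1}^q\sigma_i(R_j)\le\big(C^q(q!)^{-1/d}\big)^m .
\]
For $q=q(d,\nu,M)$ large, it follows that $\sigma_q(R_{m-1}\cdots R_0)\le2^{-Mm}$ for all $m$. The image of the unit ball of $\mathcal{S}_0$ in $\mathcal{S}_m$ thus lies within $2^{-Mm}$ of a ball of radius $2^{md/2}$ in a subspace of dimension less than $q$. It can therefore be covered by $(C2^{m(M+d)})^q$ balls of radius $2^{1-Mm}$. Choosing $m$ with $2^{-m-1}s<\rho\le2^{-m}s$ proves the lemma for fixed $\lambda$.

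In general, take $\lambda'$ from a $\rho^{M+d}$-net in $[-n,n]$, with $|\lambda-\lambda'|\le\rho^{M+d}$. Let $w\in H^1_0(B(z,s))$ solve $-\dv(A\nabla w)-\lambda'w=(\lambda-\lambda')u$. Then $u-w$ is a solution with parameter $\lambda'$, and $\|w\|_{L^2}\le C\rho^{M+d}$ by \eqref{coer}. This multiplies the number of classes by at most $C\rho^{-M-d}$.
\end{proof}

We next study the first-order effect of a bump in the coefficients. Put $R=4\sqrt d$. For $a\in\M_+$ let $G_a$ be the fundamental solution of $-\dv(a\nabla)$ that is homogeneous of degree $2-d$. For a polynomial $P$ and $F\in C_c^\infty(B(0,R);\M)$, define
\[
W=W[a,P,F]=G_a*\dv(F\nabla P).
\]
Then
\begin{equation}\label{W}
-\dv(a\nabla W)=\dv(F\nabla P),\qquad |W(y)|+(1+|y|)|\nabla W(y)|\le C(1+|y|)^{1-d}.
\end{equation}
Fix a norm on $\mathcal{P}_n$, and let $\Sigma_n=\{P\in\mathcal{P}_n:P(0)=0,\ \|P\|=1\}$.

\begin{lemma}\label{onto}
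Let $d\ge3$, $n,\ell\ge2$, and let $\mathcal{K}\subset\M_+$ be compact. There exist $F_1,\dots,F_J\in C_c^\infty(B(0,R);\M)$ with the following property. Put $F_t=\sum t_jF_j$ for $t\in\R^J$. Then for $a\in\mathcal{K}$, $P\in\Sigma_n$ and $|y_0|\le\sqrt d$, the linear map
\begin{equation}\label{T}
T_{a,P,y_0}:\R^J\to V_\ell,\qquad t\mapsto\big(j^\ell_{y_0}F_t,\ \pi j^\ell_{y_0}W[a,P,F_t]\big),
\end{equation}
is onto, and it has a right inverse whose norm is bounded uniformly in $(a,P,y_0)$.
\end{lemma}

\begin{proof}
By continuity and compactness, it is enough to fix $(a,P,y_0)$ and prove surjectivity when $F$ ranges over all of $C_c^\infty(B(0,R);\M)$. The first component is clearly onto. So it suffices to obtain every value of the second component from bumps $F=bI$, with $b$ a scalar function supported in $B(0,R)\setminus\{y_0\}$.

For such $F$, the jet $j^\ell_{y_0}W$ lies in the space $\mathcal{N}=\{p\in\mathcal{P}_\ell:\dv(a\nabla p)=0\}$, which $\pi$ maps onto $\pi\mathcal{P}_\ell$. We show that these jets fill $\mathcal{N}$. Suppose that a functional $p\mapsto Q(\partial)p(0)$, with $Q\in\mathcal{P}_\ell$, annihilates all of them. Put $w(y)=(Q(\partial)G_a)(y_0-y)$. An integration by parts gives $\int b\,\nabla P\cdot\nabla w=0$ for all $b$. By analyticity,
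\begin{equation}\label{orth}
\nabla P\cdot\nabla w=0\quad\text{in }\R^d\setminus\{y_0\}.
\end{equation}

Move the origin to $y_0$. Away from the origin, $w$ is a finite sum of homogeneous functions of negative degrees. Suppose that $w\not\equiv0$ there, and let $w_*$ and $P_*$ be the nonzero homogeneous parts of highest degree in $w$ and $P$. Then $\nabla P_*\cdot\nabla w_*=0$ by \eqref{orth}. After a change of sign, the cone $\{P_*>0\}$ is nonempty. Since $P_*$ has positive degree, Euler's identity shows that $\nabla P_*\neq0$ in this cone. Along an integral curve of $\nabla P_*/|\nabla P_*|$ starting in the cone, both $P_*$ and $|y|$ increase. The curve tends to infinity, because on a bounded curve $P_*$ would increase at a rate bounded below. The function $w_*$ is constant on the curve and vanishes at infinity. Hence $w_*=0$ in the cone, and by analyticity $w_*\equiv0$. This is a contradiction.

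Thus $Q(\partial)G_a$ is supported at the origin. Taking Fourier transforms, we see that $a\xi\cdot\xi$ divides $Q(\xi)$. So the functional vanishes on $\mathcal{N}$, as required.
\end{proof}

\begin{lemma}\label{tube}
Let $Y$ be a semialgebraic subset of codimension at least $k$ in a Euclidean space $V$. Let $T:\R^J\to V$ be linear, and suppose that $T$ and some right inverse of $T$ have norm at most $C_0$. If $t$ is uniformly distributed in $[-1,1]^J$, then
\[
\mathbb{P}\big\{\dist(\Psi+Tt,\,SY)\le\eta\big\}\le C\eta^k
\]
for all $\eta>0$, all $\Psi\in V$, and all linear isomorphisms $S$ of $V$. The constant $C$ depends only on $Y$, $J$ and $C_0$.
\end{lemma}

\begin{proof}
The Zariski closure of $Y$ has codimension at least $k$. Its image under $S$ is defined by polynomials whose degrees do not depend on $S$. By Wongkew's theorem \cite{W}, for $\eta\le1$ the $\eta$-neighborhood of such a set meets any ball of a given radius in volume at most $C\eta^k$, where $C$ depends only on the degrees, the radius and $\dim V$. The random vector $\Psi+Tt$ has a bounded density supported in a ball of bounded radius. The lemma follows.
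\end{proof}

\section{Proof of Theorems \ref{trans} and \ref{main}}\label{s4}

\begin{proof}[\bf Proof of Theorem \ref{trans}]
Replacing $Z_\ell$ by its closure in $\mathcal{J}_\ell$ does not change its dimension, so we assume that $Z_\ell$ is closed.

Fix an integer $n\ge2$ and a ball $B(x_*,2s)$ whose closure is embedded in $X$. Call $(\lambda,u,x)$ \emph{admissible} for $A$ if $u$ solves \eqref{eq} in $B(x_*,2s)$ and
\begin{equation}\label{adm}
|\lambda|\le n,\qquad |u|\le n,\qquad |x-x_*|\le s,\qquad \max_{1\le|\alpha|\le n}|\partial^\alpha u(x)|\ge1/n .
\end{equation}
Let $\mathcal{B}$ be the set of $A\in\mathcal{A}$ that have an admissible triple with $(\lambda,j^\ell_xA,j^\ell_xu)\in Z_\ell$ for all $\ell\ge n$. By interior Schauder estimates, $\mathcal{B}$ is closed.

The gradient of a non-constant solution cannot vanish to infinite order at a point $x$. Otherwise $\lambda u(x)=0$, so $u-u(x)$ also solves \eqref{eq}, and it is zero by strong unique continuation \cite{AKS}. Hence every $A$ for which the conclusion of the theorem fails lies in one of countably many sets $\mathcal{B}$, given by rational balls and integers $n$. It remains to prove that $\mathcal{B}$ has empty interior.

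Fix $A_0\in\mathcal{A}$ and an integer $K\ge n+2$. We will find $A\notin\mathcal{B}$ such that $A-A_0$ is supported in $B(x_*,2s)$ and is arbitrarily small in $C^{K-1}$.

\medskip
\noindent{\it Step 1. The random perturbation.}
Choose $\nu$ so that all matrices close enough to the values of $A_0$ on $\overline B(x_*,2s)$ satisfy \eqref{ell}. Choose $s_0<s/2$ with $ns_0^2\le c_0(d,\nu)$. Let $D$ be given by Lemma \ref{entropy} with $M=2(K+n+1)$, and put
\begin{equation}\label{exps}
D_1=D+d(K+n+1)+\dim\mathcal{P}_n+2,\qquad k=2(D_1+d+1).
\end{equation}
Only now do we choose $\ell\ge n$, so large that $\codim Z_\ell\ge k+1$. Then
\[
Y=\{(a,\pi p):(\lambda,a,p)\in Z_\ell\text{ for some }\lambda\}
\]
is semialgebraic and has codimension at least $k$ in $V_\ell$. Let $F_1,\dots,F_J$ be given by Lemma \ref{onto} for $n$, $\ell$ and $\mathcal{K}=A_0(\overline B(x_*,2s))$. In the rest of the proof, constants may depend on all of these choices, but not on $r$, on the random variables, or on the solution.

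For small $r>0$ put $\delta=r^K$ and
\begin{equation}\label{rand}
A(x)=A_0(x)+\delta\sum_{z}F_{t_z}\Big(\frac{x-z}{r}\Big),\qquad z\in r\mathbb{Z}^d\cap B(x_*,5s/4),
\end{equation}
where the $t_z$ are independent and uniformly distributed in $[-1,1]^J$. On the torus the perturbation is extended periodically. The supports of the bumps have bounded overlap, so
\begin{equation}\label{small}
\|A-A_0\|_{C^{K-1}}\le Cr .
\end{equation}
Moreover, every derivative of $y\mapsto A(z+ry)$ is bounded uniformly in $r$.

Let $\mathcal{E}_z$ be the event that some admissible triple has $|x-z|\le\sqrt d\,r$ and $(\lambda,j^\ell_xA,j^\ell_xu)\in Z_\ell$. This is a closed set of parameters. We claim that
\begin{equation}\label{claim}
\mathbb{P}(\mathcal{E}_z)\le Cr^{d+1}.
\end{equation}
There are at most $Cr^{-d}$ points $z$, so \eqref{claim} gives $\mathbb{P}\{A\in\mathcal{B}\}\le Cr$. Together with \eqref{small}, this proves the theorem.

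To prove \eqref{claim}, fix $z$ and all $t_{z'}$ with $z'\ne z$. Write $t=t_z$, and let $A'$ be the matrix \eqref{rand} with $t_z=0$. Thus $A'$ does not depend on $t$. For any function $f$ write $\tilde f(y)=f(z+ry)$, and put $a=A_0(z)$. Then
\begin{equation}\label{At}
\tilde A=\tilde A'+\delta F_t,\qquad |\tilde A'(y)-a|\le Cr(1+|y|).
\end{equation}
In Steps 2 and 3 we consider a value of $t$ for which $\mathcal{E}_z$ occurs, and a corresponding triple $(\lambda,u,x)$. We write $x=z+ry_0$.

\medskip
\noindent{\it Step 2. The shape of $u$ at scale $r$.}
By \eqref{small} and Schauder estimates, $u$ is bounded in $C^{n+1}(B(z,s_0))$. Write
\[
j^n_0\tilde u=u(z)+hP,\qquad P\in\Sigma_n .
\]
The last condition in \eqref{adm} gives $cr^n\le h\le C$ for small $r$. By Taylor's formula, the function $v=(\tilde u-u(z))/h$ satisfies
\begin{equation}\label{vP}
\|v-P\|_{C^2(B(0,2R))}\le Cr^{n+1}/h\le Cr .
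\end{equation}
It solves $-\dv(\tilde A\nabla v)=r^2\lambda v+\kappa$ with $\kappa$ a constant, and $\kappa$ is bounded by \eqref{vP}. Hence every derivative of $v$ is bounded in $B(0,3R/2)$.

\medskip
\noindent{\it Step 3. The effect of the bump at $z$.}
Let $\Omega=B(0,s_0/r)$. By \eqref{coer} there is a unique $w\in H^1_0(\Omega)$ with
\begin{equation}\label{w}
-\dv(\tilde A'\nabla w)-r^2\lambda w=\dv(F_t\nabla v),
\end{equation}
and $\|\nabla w\|_{L^2}\le C$. Define $u^0$ in $B(z,s_0)$ by
\begin{equation}\label{split}
\tilde u=\tilde u^0+\delta h\,w .
\end{equation}
By \eqref{At} and \eqref{w},
\begin{equation}\label{u0}
-\dv(A'\nabla u^0)=\lambda u^0\ \text{ in }B(z,s_0),\qquad \|u^0\|_{L^2(B(z,s_0))}\le C .
\end{equation}

We compare $w$ with $W=W[a,P,F_t]$. Let $\varphi\in C_c^\infty(\Omega)$ be equal to $1$ on $B(0,s_0/(2r))$, with $|\nabla\varphi|\le Cr$. By \eqref{W} and \eqref{w}, the function $e=w-\varphi W\in H_0^1(\Omega)$ satisfies
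\[
-\dv(\tilde A'\nabla e)-r^2\lambda e=\dv\Big(F_t\nabla(v-P)+\tilde A'\nabla(\varphi W)-a\nabla W\Big)+r^2\lambda\varphi W .
\]
Since $d\ge3$, the function $(1+|y|)^{1-d}$ is square integrable. Using \eqref{W}, \eqref{At} and \eqref{vP}, we see that the vector field in parentheses is $O(r)$ in $L^2(\Omega)$, and that $\|W\|_{L^2}\le C$. Poincar\'e's inequality on $\Omega$ gives $\|e\|_{L^2}\le Cr^{-1}\|\nabla e\|_{L^2}$. Testing the equation with $e$ therefore yields $\|\nabla e\|_{L^2}\le Cr$.

By Sobolev's inequality, $\|w-W\|_{L^2(B(0,R))}\le Cr$. By Step 2 and interior estimates, every derivative of $w$ and of $W$ is bounded in $B(0,R)$. Interpolation with a sufficiently high derivative gives
\begin{equation}\label{wW}
\|w-W\|_{C^\ell(B(0,R))}\le Cr^{1/2}.
\end{equation}

\medskip
\noindent{\it Step 4. The union bound.}
We divide the set of all possible data $(u^0,y_0,P,h)$ into classes that do not depend on $t$.
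\begin{itemize}
\item The solutions of \eqref{u0} with $|\lambda|\le n$ are divided into $Cr^{-D}$ classes by Lemma \ref{entropy}, with $\rho=2\sqrt d\,r$. After rescaling, each of them has bounded derivatives of all orders in $B(0,2\sqrt d)$. By interpolation, two functions $\tilde u^0$ from the same class differ by at most $Cr^{M/2}=Cr^{K+n+1}$ in $C^\ell(B(0,2\sqrt d))$.
\item The points $y_0$ are divided into sets of diameter $r^{K+n+1}$.
\item The sphere $\Sigma_n$ is divided into sets of diameter $r$.
\item The interval $[cr^n,C]$ containing $h$ is divided into at most $Cr^{-2}$ intervals, on each of which $\log h$ varies by at most $r$.
\end{itemize}
By \eqref{exps}, there are at most $Cr^{-D_1}$ classes in all.

Fix a class and a representative $(u^*,y^*,P^*,h^*)$ of it. Suppose that the data obtained in Steps 2 and 3 belong to this class, and consider
\[
\Psi=\Big(\delta^{-1}j^\ell_{y_0}\tilde A,\ (\delta h^*)^{-1}\pi j^\ell_{y_0}\tilde u\Big)\in V_\ell .
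\]
Since $(j^\ell_xA,\pi j^\ell_xu)\in Y$, we have $\Psi\in SY$, where $S$ is a linear isomorphism of $V_\ell$ determined by $r$, $\delta$ and $h^*$. On the other hand, $\delta h^*\ge cr^{K+n}$. So \eqref{At}, \eqref{split}, \eqref{wW} and the choice of the classes give
\[
\Psi=\Psi^*+T_{a,P^*,y^*}\,t+O(r^{1/2}),\qquad
\Psi^*=\Big(\delta^{-1}j^\ell_{y^*}\tilde A',\ (\delta h^*)^{-1}\pi j^\ell_{y^*}\tilde u^*\Big).
\]
Consequently,
\[
\dist\big(\Psi^*+T_{a,P^*,y^*}\,t,\ SY\big)\le Cr^{1/2}.
\]
In this inequality only $t$ is random. By Lemmas \ref{onto} and \ref{tube}, it holds with probability at most $Cr^{k/2}$. Summing over the classes, we find that the conditional probability of $\mathcal{E}_z$ is at most
\[
Cr^{k/2-D_1}=Cr^{d+1}.
\]
Integrating over the other variables $t_{z'}$ gives \eqref{claim}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By Lemma \ref{codim}, Theorem \ref{trans} applies to the sets \eqref{Z}. Let $\mathcal{G}$ be the resulting residual set. If $\mu(u,x)=\infty$, then by \eqref{nak} the jet $(\lambda,j^\ell_xA,j^\ell_xu)$ lies in $Z_\ell$ for every $\ell$. This is impossible when $A\in\mathcal{G}$ and $u$ is not constant.
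\end{proof}

\begin{remark}\label{sph}
The same argument shows that, for $A\in\mathcal{G}$, the restriction of a non-constant solution to any Euclidean sphere has only critical points of finite multiplicity.
\end{remark}

\begin{remark}
For $d\ge3$, the formula $A=\sqrt{\det g}\,g^{-1}$ is a bijection between Riemannian metrics in a chart and positive symmetric matrix fields. The perturbations \eqref{rand} are compactly supported in a chart. Hence, for a generic smooth metric on any manifold of dimension at least three, every non-constant harmonic function on a connected open subset has only isolated critical points.
\end{remark}

\section{Doubling indices and critical sets}

\begin{proof}[\bf Proof of Theorem \ref{count}]
Let $B=B(0,r)$ and $B'=B(0,3r/2)$. Suppose that there is a sequence of solutions $u_i$, with centers $x_i$, for which one of the two quantities in \eqref{count1} tends to infinity. In the periodic case we may assume that $x_i$ converges; otherwise $x_i=x_0$. Normalize $u_i$ so that $\fint_{B(x_i,r)}u_i^2=1$. By the doubling condition, a subsequence of $f_i=u_i(x_i+\cdot)$ converges in $C^\infty(\overline{B'})$ to a solution $f$ for a translate of $A$. Since $f(0)=0$ and $\fint_Bf^2=1$, the limit is not constant.

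By Theorem \ref{main} and Remark \ref{sph}, all critical points of $f$ and of $f|_{\partial B}$ have finite multiplicity. Lemma \ref{stable}, applied in dimensions $d$ and $d-1$, gives an integer $m$ and an open neighborhood $\mathcal{U}$ of $f$ in $C^\infty(\overline{B'})$ with the following property. Every $g\in\mathcal{U}$ has at most $m$ critical points in $\overline B$, and $g|_{\partial B}$ has at most $m$ critical points. Since $f_i\in\mathcal{U}$ for large $i$, the number of critical points stays bounded.

Now let $g\in\mathcal{U}$, and let $c$ be a regular value of both $g$ and $g|_{\partial B}$. A small perturbation within $\mathcal{U}$ turns $g$ into a Morse function on the manifold with boundary $\overline B$, and it changes $\{g\le c\}\cap\overline B$ only by an isotopy. By Morse theory on manifolds with boundary \cite{Br}, this set has total Betti number at most $2m$. The same bound holds for $\{g\ge c\}\cap\overline B$.

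If $c_1<c_2$ are two such regular values, the Mayer--Vietoris sequence shows that $\{c_1\le g\le c_2\}\cap\overline B$ has total Betti number at most $4m+1$. By Sard's theorem, every level set of $g$ in $\overline B$ is a decreasing intersection of sets of this form. By the continuity of \v{C}ech cohomology, its total Betti number is also at most $4m+1$. Taking $g=f_i$, we reach a contradiction.
\end{proof}

\begin{cor}\label{finite}
Let $d\ge3$ and $1\le k<\infty$. For $A$ in a residual subset of $C^k(X;\M_+)$, the critical set of every non-constant solution of \eqref{eq} in a connected open set has Hausdorff dimension zero.
\end{cor}

\begin{proof}
Fix an integer $n\ge1$ and a ball $B$ whose double $2B$ has closure embedded in $X$. Consider the solutions in $2B$ with $|\lambda|\le n$, $|u|\le n$ and $\operatorname{osc}_Bu\ge1/n$. Let $\mathcal{O}$ be the interior of the set of $A\in C^k$ for which all of these solutions satisfy
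\[
\mathcal{H}^{1/n}_\infty(\mathcal{C}(u)\cap\overline B)\le1/n ,
\]
where $\mathcal{H}^s_\infty$ denotes Hausdorff content.

We claim that $\mathcal{G}\subset\mathcal{O}$. Let $A_i\to A\in\mathcal{G}$ in $C^k$, and let $u_i$ be solutions for $A_i$ in the class above. A subsequence converges in $C^1(\overline B)$ to a non-constant solution $u$ for $A$. The set $\mathcal{C}(u)\cap\overline B$ is finite, and any neighborhood of it contains $\mathcal{C}(u_i)\cap\overline B$ for large $i$. So the contents of these sets tend to zero, which proves the claim.

Thus $\mathcal{O}$ is open and dense. We intersect these sets over all $n$ and all rational balls. By unique continuation \cite{AKS}, a non-constant solution has positive oscillation on every ball, and the corollary follows.
\end{proof}

\section{Homogenization}

We use the uniform doubling inequality of Lin and Shen \cite[Theorem 1.2]{LSn}, in the form in which it is applied in \cite[Section 4]{LS2}. Let $A$ be elliptic, periodic and Lipschitz. There is $\rho_0>0$ such that, if $\mathcal{L}_\e v=0$ in $E_2$ and $\fint_{E_2}v^2\le4^N\fint_{E_1}v^2$, then
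\begin{equation}\label{LSd}
\fint_{B(x,2\rho)}v^2\le C(N)\fint_{B(x,\rho)}v^2\qquad\text{for }x\in E_{1/2},\ 0<\rho\le\rho_0 .
\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{hom} (i) and (ii)]
Fix $x\in E_{1/2}$ and put $v=u_\e-u_\e(x)$. By local boundedness,
\[
u_\e(x)^2=v(0)^2\le C\fint_{E_1}v^2 .
\]
Together with \eqref{dbl}, this gives $\fint_{E_2}v^2\le C4^N\fint_{E_1}v^2$. So \eqref{LSd} holds for $v$ with $\rho=\rho_0\e$. The function $v(\e y)$ is therefore a solution for $A$ in $B(x/\e,2\rho_0)$, it vanishes at the center, and its doubling index is at most $C(N)$.

If $A\in\mathcal{G}$, Theorem \ref{count} shows that $u_\e$ has at most $C(N)$ critical points in $B(x,\rho_0\e)$. We can cover $E_{1/2}$ by $C\e^{-d}$ such balls, and \eqref{hom1} follows. The left side of \eqref{mink} is then at most $C(N)\e^{-d}r^d$, which is at most $C(N)r^2$ when $r^{d-2}\le\e^d$. If \eqref{inv} holds, then \eqref{mink} with $r$ comparable to $\e$ shows that $C(N)\e^{2-d}$ of these balls suffice to cover $\mathcal{C}(u_\e)\cap E_{1/2}$. This proves (i).

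For a general $A$, the estimate of Naber and Valtorta \cite{NV}, applied to $v(\e y)$, gives
\[
\mathcal{H}^{d-2}\big(\mathcal{C}(u_\e)\cap B(x,c\e)\big)\le C(N)\e^{d-2}.
\]
Summing over $C\e^{-d}$ balls proves (ii).
\end{proof}

For the examples we prescribe the solution first and then find the coefficients, following an idea of Calabi \cite{Ca}. Let $2\le n\le d-1$, and write $y'=(y_1,\dots,y_n)$.

\begin{lemma}\label{ex}
Let $Q(y')=\frac12\sum_{i=1}^n q_iy_i^2$, where $q_1=1$, all $q_i\neq0$, and $\sum q_i=0$. Let $g$ be a smooth function on $\R$ such that $g(s)-s$ has period $8$. Then there exist $\beta>0$, a smooth, symmetric, elliptic, $8\mathbb{Z}^d$-periodic matrix $A$, and a solution $f$ of $\dv(A\nabla f)=0$ in $\R^d$, such that $f-y_d$ is $8\mathbb{Z}^d$-periodic and
\[
f(y)=\beta Q(y')+g(y_d)\qquad\text{for }|y'|\le1 .
\]
\end{lemma}

\begin{proof}
We work in $y'\in[-4,4]^n$ and extend periodically. For $j=1,2,3,4$ let $\varphi_j(y')$ be a cutoff with values in $[0,1]$, equal to $1$ for $|y'|\le j/2$ and supported in $|y'|<(j+1)/2$. Put
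\[
f=y_d+(g(y_d)-y_d)\varphi_2+\beta Q\varphi_4 .
\]
Let $\omega$ be the antisymmetric matrix whose only nonzero entries are
\[
\omega_{ij}=\frac{\beta}{n}(y_j\partial_iQ-y_i\partial_jQ)\quad(i,j\le n),\qquad \omega_{d1}=-\omega_{1d}=y_1g'(y_d).
\]
With $(\dv\omega)_i=\sum_j\partial_j\omega_{ij}$, a direct computation gives
\[
\dv\omega=\beta\nabla Q-g''(y_d)y_1e_1+g'(y_d)e_d .
\]
The vector field
\[
\mathbf{j}=\dv(\varphi_4\omega)+\beta'(1-\varphi_3)e_d
\]
is smooth, periodic and divergence free, for any constant $\beta'>0$.

For $|y'|\le1$ we have $\mathbf{j}=A_1\nabla f$, where $A_1=I-\beta^{-1}g''(y_d)\,e_1\otimes e_1$. This matrix is positive definite if $\beta$ is large. Since $\partial_df=1$ wherever $\varphi_3\ne1$, for $1/2\le|y'|\le2$ we have
\[
\mathbf{j}\cdot\nabla f\ge\beta^2|\nabla Q|^2-C\beta>0
\]
if $\beta$ is large, whatever the value of $\beta'$. Fix such a $\beta$. For $|y'|\ge2$ we have $\mathbf{j}\cdot\nabla f\ge\beta'-C(\beta)$, which is positive if $\beta'$ is large. Hence, for $|y'|\ge1/2$, the matrix
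\[
A_2=\frac{\mathbf{j}\otimes\mathbf{j}}{\mathbf{j}\cdot\nabla f}+I-\frac{\nabla f\otimes\nabla f}{|\nabla f|^2}
\]
is smooth and positive definite, and $A_2\nabla f=\mathbf{j}$. We take $A=\varphi_1A_1+(1-\varphi_1)A_2$. Then $A\nabla f=\mathbf{j}$ everywhere.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{hom} (iii)]
Whenever $f$ is a solution with $f-y_d$ periodic, the functions $u_\e=\e(f(x/\e)-f(0))$ converge uniformly to $x_d$. So they satisfy \eqref{dbl} with a fixed $N$ for small $\e$.

First apply Lemma \ref{ex} with $n=2$ and $g=0$ on $[-1,1]$. Then $\nabla f=0$ on the $(d-2)$-dimensional set $\{y_1=y_2=0,\ |y_d|\le1\}$ and on its translates by $8\mathbb{Z}^d$. Each period cell of $\mathcal{L}_\e$ thus contains a part of $\mathcal{C}(u_\e)$ of measure at least $c\e^{d-2}$. Since $E_{1/2}$ contains $c\e^{-d}$ cells, we obtain $\mathcal{H}^{d-2}(\mathcal{C}(u_\e)\cap E_{1/2})\ge c\e^{-2}$.

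Next take $n=d-1$ and $g'(0)=0\neq g''(0)$. Then $f$, which equals $y_d+\chi_d$ up to a constant, has a nondegenerate critical point at the origin. The corrector depends continuously on $A$ in $C^2$, so such a point persists for all nearby smooth periodic matrices. For each of them, $u_\e$ has at least $c\e^{-d}$ critical points in $E_{1/2}$.
\end{proof}

\begin{remark}
In the first example $f$ itself vanishes on $\{y_1=y_2=0,\ |y_d|\le1\}$ and on its translates by lattice vectors orthogonal to $e_d$. The singular set $\{u_\e=0,\ \nabla u_\e=0\}$ therefore has measure at least $c\e^{-1}$ in $E_{1/2}$. So without \eqref{inv}, the estimate \eqref{haus} can fail even for the singular set, although the nodal set has uniformly bounded measure \cite{LSn}.
\end{remark}

\end{document}
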